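\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title{The asymmetry exponent of Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\def\epsilon{\varepsilon}
\def\phi{\varphi}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Curr}{\operatorname{Curr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\cvn}{\mathrm{cv}_N}

\begin{document}

\begin{abstract}
Handel and Mosher proved that the stretch factor of an outer automorphism of $F_N$ is bounded by a power of the stretch factor of its inverse. We show that for every $N\ge 3$ the optimal exponent is $2N-2$, and that the same number governs the asymmetry of the Lipschitz metric on Outer space.

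It follows that for $N\ge 3$ the longest possible inverse of an automorphism of length $n$ has length of order $n^{2N-1}$, and that the corresponding order for outer automorphisms is $n^{2N-2}$.
\end{abstract}

\maketitle

\section{Introduction}

A pseudo-Anosov mapping class and its inverse have the same dilatation. In $GL(N,\mathbb Z)$ this symmetry fails, but the failure is easy to measure. By Cramer's rule the inverse of a matrix with entries of size $n$ has entries of size $O(n^{N-1})$. The spectral radii satisfy $\rho(A^{-1})\le \rho(A)^{N-1}$, and the exponent $N-1$ is optimal in both statements.

For $\phi\in\Out(F_N)$ the role of the spectral radius is taken by the \emph{stretch factor} $\lambda(\phi)$, the largest exponential growth rate of a conjugacy class under iteration of $\phi$. Handel and Mosher~\cite{HM} proved that for exponentially growing $\phi$ the ratio $\log\lambda(\phi^{-1})/\log\lambda(\phi)$ is bounded in terms of $N$. Algom-Kfir and Bestvina~\cite{AB} gave a geometric proof, which produces a bound exponential in $N$. Dowdall, Kapovich and Leininger~\cite{DKL} showed that no bound independent of $N$ exists, even for \emph{iwips}, the elements with no periodic conjugacy class of nontrivial proper free factors. To our knowledge the optimal bound has not been determined for any $N\ge 3$, nor has its order of growth. In this paper we compute it.

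\begin{thm}\label{thm:A}
Let $N\ge 3$. Every $\phi\in\Out(F_N)$ satisfies
\[
\lambda(\phi^{-1})\le \lambda(\phi)^{2N-2}.
\]
The supremum of $\log\lambda(\phi^{-1})/\log\lambda(\phi)$ over all iwips $\phi\in \Out(F_N)$ equals $2N-2$.
\end{thm}

So the exponent for the free group is exactly twice the exponent for its abelianization. The same bound holds for every dual pair of attracting laminations, which is the generality of~\cite{HM}; see Corollary~\ref{cor:lam}.

To explain where Theorem~\ref{thm:A} comes from, we recall the approach of~\cite{AB}. For points $X,Y$ of the unprojectivized Outer space $\cvn$, let $\Lip(X,Y)$ be the least Lipschitz constant of a map $X\to Y$ compatible with the markings. On graphs of volume one, $d=\log\Lip$ is a non-symmetric metric. Algom-Kfir and Bestvina bound $d(Y,X)$ by a multiple of $d(X,Y)$ plus the difference of the values of an $\Out(F_N)$-invariant potential at $X$ and $Y$. Along an orbit the potential cancels. With a different potential, and at the price of an additive constant, we obtain the best possible multiple.

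\begin{thm}\label{thm:B}
Let $N\ge 2$. There is an explicit $\Out(F_N)$-invariant function $\Psi:\cvn\to(0,\infty)$ such that for all $X,Y\in\cvn$
\[
\Lip(Y,X)\le (2N-1)\,\frac{\Psi(X)}{\Psi(Y)}\,\Lip(X,Y)^{2N-2}.
\]
For $N\ge 3$ no such inequality holds with a smaller exponent, whatever the constant and the invariant function, even on a single $\Out(F_N)$-orbit.
\end{thm}

There is also a purely combinatorial version of the problem. Fix a basis $x_1,\dots,x_N$ of $F_N$. For $\Phi\in\Aut(F_N)$ put $|\Phi|=\sum_i|\Phi(x_i)|$, and for $\phi\in\Out(F_N)$ let $|\phi|$ be the minimum of $|\Phi|$ over the representatives of $\phi$. Ladra, Silva and Ventura~\cite{LSV} introduced the functions
\[
\alpha_N(n)=\max\{|\Phi^{-1}| : |\Phi|\le n\},\qquad
\beta_N(n)=\max\{|\phi^{-1}| : |\phi|\le n\}.
\]
They showed that $\alpha_2$ is quadratic and $\beta_2$ is linear. For $N\ge 3$ they gave lower bounds of degree $N$ for $\alpha_N$ and $N-1$ for $\beta_N$, and deduced from~\cite{AB} a polynomial upper bound for $\beta_N$. The true orders were left open. We write $\asymp$ for equality up to multiplicative constants depending only on $N$.

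\begin{cor}\label{cor:C}
For $N\ge 3$ we have $\alpha_N(n)\asymp n^{2N-1}$ and $\beta_N(n)\asymp n^{2N-2}$ as $n\to\infty$.
\end{cor}

Our starting point is the idea with which Kapovich and Lustig~\cite{KL3} constructed domains of discontinuity for subgroups of $\Out(F_N)$. The intersection form between trees and geodesic currents is invariant. Hence an object moving in one of the two spaces can be controlled by pairing it with a fixed object of the other, provided one stays away from pairs with zero intersection. In~\cite{KL3} this is combined with compactness, and it gives properness with no rate. Here we attach to a graph a specific current, whose pairing with a fixed tree \emph{cannot increase} when the graph is folded. At the start of a folding sequence the pairing can be computed exactly. At the end it dominates the Lipschitz constant of the inverse map, which is a quantitative form of avoiding the zero set.

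The current is a sum of paths joining $N$ auxiliary points, which we call \emph{pins}. Monotonicity requires the pins to meet every cycle of every graph in the folding sequence, and we arrange this by choosing them in the last graph and pulling them back. The fundamental groupoid of a graph of rank $N$ with $N$ base points is free on $2N-1$ generators. The exponent $2N-2$ is the one that Cramer's rule would give in that dimension.

The current is defined by counting rooted spanning forests, as in Kirchhoff's theory of electrical networks. We take the word ``grove'' from~\cite{KW}, and Lemma~\ref{lem:foster} is a form of Foster's identity~\cite{Fo}. Our extremal examples combine a unipotent chain, of the kind that gives the exponent $N-1$ in~\cite{LSV}, with a chain of partial conjugations. We turn them into iwips by multiplying by elements of a finite set, in the manner of Abels, Margulis and Soifer~\cite{AMS}. This step uses the dynamics on currents that underlies~\cite{KL3}.

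The restriction $N\ge 3$ in the sharpness statements is necessary, since $\lambda(\phi)=\lambda(\phi^{-1})$ in rank two. We do not know whether the supremum in Theorem~\ref{thm:A} is attained. Algom-Kfir and Bestvina also compare the length of an arbitrary path in Outer space with that of the reversed path, and we make no claim about the best constant in that comparison.

\section{Outer space, cyclic words and geodesic currents}\label{sec:background}

We collect the standard facts that are needed later. More background can be found in~\cite{FM,Ka}.

\subsection{Outer space}
A point $X\in\cvn$ is a finite connected metric graph, with all vertices of valence at least three, together with an identification of $\pi_1(X)$ with $F_N$ up to conjugation. For $g\in F_N$ let $\|g\|_X$ be the length of the shortest loop in the free homotopy class of $g$. The group $\Out(F_N)$ acts by changing the marking, so that $\|g\|_{X\phi}=\|\phi(g)\|_X$. We have
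\[
\Lip(X,Y)=\max_{g\ne 1}\frac{\|g\|_Y}{\|g\|_X},
\]
and the maximum is attained on a finite set of \emph{candidates}, which depends only on the marked graph underlying $X$; see~\cite{FM}.

Let $R$ be the rose with petals $x_1,\dots,x_N$ of length one. Put $\|g\|=\|g\|_R$ and $\Lip(\phi)=\Lip(R,R\phi)$. Then $\Lip(R\phi,R)=\Lip(\phi^{-1})$ and
\[
\lambda(\phi)=\lim_{k\to\infty}\Lip(\phi^k)^{1/k}\le \Lip(\phi).
\]
For an iwip, $\lambda(\phi)$ is the Perron--Frobenius eigenvalue of a train track representative, and $\lambda(\phi)>1$.

\subsection{Axes and cancellation}
Denote by $A_g$ the axis of $g\ne 1$ in the Cayley tree of a basis of $F_N$. With lengths measured in that basis, we use three elementary facts.
\begin{enumerate}
\item[(A1)] If $g$ and $h$ do not commute, then $A_g\cap A_h$ has length at most $\|g\|+\|h\|$.
\item[(A2)] $\|gh\|\ge 2\,d(A_g,A_h)$.
\item[(A3)] $d(s,gs)=\|g\|+2\,d(s,A_g)$ for every point $s$.
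\end{enumerate}

\begin{lem}\label{lem:norms}
For $\phi\in\Out(F_N)$ we have $\Lip(\phi)\le|\phi|\le 3N\Lip(\phi)$.
\end{lem}
\begin{proof}
The first inequality is clear. Let $\Phi$ represent $\phi$ and put $L=\Lip(\phi)$. By (A2) the axes of the elements $\Phi(x_i)$ are pairwise at distance at most $L$. Their $\lfloor L\rfloor$-neighborhoods are therefore pairwise intersecting subtrees, and so have a common vertex $s$. By (A3), $|s^{-1}\Phi(x_i)s|\le 3L$ for all $i$.
\end{proof}

Occurrences of words in a cyclic word are called \emph{disjoint} if they share no letter.

\begin{lem}\label{lem:survive}
Let $\Theta\in\Aut(F_N)$ and let $b\neq 1$ be cyclically reduced. Let $c$ be the cyclically reduced form of $\Theta(b)$, put $j=\lceil |\Theta|/|c|\rceil$, and let $k>2j$. If a cyclic word $w$ has $r$ disjoint occurrences of $b^{\pm k}$, then the cyclic word $\Theta(w)$ has $r$ disjoint occurrences of $c^{\pm(k-2j)}$.
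\end{lem}
\begin{proof}
Let $f$ be the map of the Cayley tree induced by $\Theta$, and put $B=|\Theta|$. By bounded cancellation~\cite{Co,BFH1}, the image of a segment $[p,q]$ lies in the $B$-neighborhood of $[f(p),f(q)]$. In particular $f(A_w)$ lies in the $B$-neighborhood of $A_{\Theta(w)}$. Let $[p,q]\subseteq A_w$ be a lift of one of the occurrences. Removing $B$ edges at each end of $[f(p),f(q)]$ leaves a segment $J\subseteq A_{\Theta(w)}$ whose label contains $c^{\pm(k-2j)}$. Apply bounded cancellation to rays of $A_w$. It shows that $J$ lies after the projection of $f(p)$ to $A_{\Theta(w)}$, and before the projection of $f(p')$ for every $p'\ge q$. Hence the segments $J$ coming from different lifts share no edge.
\end{proof}

\subsection{Geodesic currents}
Let $\Curr(F_N)$ be the space of geodesic currents on $F_N$. A current $\mu$ is determined by its weights $\mu(v)\ge 0$ on the nontrivial reduced words $v$, and convergence of currents means convergence of all weights. For the counting current $\eta_g$ of $g\ne 1$, the weight $\eta_g(v)$ is the number of occurrences of $v^{\pm1}$ in the cyclic word $g$. The currents $\eta_g/\|g\|$ lie in a compact subset of $\Curr(F_N)-\{0\}$. The group $\Out(F_N)$ acts continuously and linearly, with $\phi\eta_g=\eta_{\phi(g)}$. We write $[\mu]$ for the class of $\mu\ne 0$ in the projectivized space $\mathbb P\Curr(F_N)$. The intersection form $\langle T,\mu\rangle$ of~\cite{KL2} is linear in the current $\mu$, and $\langle T,\eta_g\rangle$ is the translation length of $g$ in the tree $T$.

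\section{Dynamics of iwips}\label{sec:iwip}

This section is used only for the sharpness part of Theorem~\ref{thm:A}. Throughout it $N\ge 3$, so that $\Out(F_N)$ contains iwips that are \emph{atoroidal}, that is, have no periodic nontrivial conjugacy class.

In the next statement, (1) is due to Martin~\cite{Ma} (see also~\cite{Uy}), (2) is recorded in \cite[Section 3]{KL3}, and (3) is proved in~\cite{KL1}.

\begin{prop}\label{prop:ns}
Let $\theta\in\Out(F_N)$ be an atoroidal iwip.
\begin{enumerate}
\item There are distinct fixed points $[\mu_\pm(\theta)]\in\mathbb P\Curr(F_N)$ of $\theta$ such that $\theta^{\pm k}[\mu]\to[\mu_\pm(\theta)]$ as $k\to\infty$, whenever $[\mu]\ne[\mu_\mp(\theta)]$.
\item The stabilizers of $[\mu_+(\theta)]$ and $[\mu_-(\theta)]$ in $\Out(F_N)$ are virtually cyclic.
\item If $a\in F_N$ is primitive, then $[\eta_a]$ lies in the closure of every $\Out(F_N)$-orbit in $\mathbb P\Curr(F_N)$.
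\end{enumerate}
\end{prop}

We also need the following theorem of Bestvina and Feighn~\cite{BF}. Its last sentence follows from the WPD property proved there, by~\cite[Proposition 6]{BFu}.

\begin{prop}\label{prop:ff}
The free factor graph of $F_N$ is hyperbolic, and the elements of $\Out(F_N)$ that act on it loxodromically are exactly the iwips. Two iwips with no common nontrivial power have no common fixed point in its Gromov boundary.
\end{prop}

\begin{lem}\label{lem:lox}
Let $\theta_1,\theta_2$ be loxodromic isometries of a geodesic $\delta$-hyperbolic space with no common fixed point at infinity. There is $k_0$ with the following property. For all $k,l\ge k_0$ and every isometry $\psi$, one of the four isometries $\theta_i^k\psi\theta_j^l$ is loxodromic.
\end{lem}
\begin{proof}
Fix a base point $o$. Write $|g|=d(o,go)$, and let $(g\cdot h)$ be the Gromov product of $go$ and $ho$ at $o$. There is $C$ such that $(\theta_i^p\cdot\theta_j^q)\le C$ whenever $i\ne j$ or $pq<0$. Put $C'=C+\delta$. By hyperbolicity we can choose $j$ with $(\psi^{-1}\cdot\theta_j^l)\le C'$. Putting $h=\psi\theta_j^l$, we can then choose $i$ with $(\theta_i^{-k}\cdot h)\le C'$. Let $\chi=\theta_i^kh$. Expanding the Gromov products gives
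\[
(\chi\cdot\theta_i^k)\ge|\theta_i^k|-C',\qquad
(\chi^{-1}\cdot h^{-1})\ge |h|-C',\qquad
(h^{-1}\cdot\theta_j^{-l})\ge|\theta_j^l|-C'.
\]
Thus $|h|$, $|\chi|$ and these three products are as large as we please when $k_0$ is large, independently of $\psi$. Since $(\theta_i^k\cdot\theta_j^{-l})\le C$, hyperbolicity forces $(\chi\cdot\chi^{-1})\le C+3\delta$. Hence $|\chi^2|>|\chi|+2\delta$, which is the usual criterion for $\chi$ to be loxodromic.
\end{proof}

\begin{cor}\label{cor:perturb}
Let $a\in F_N$ be primitive, let $U\subseteq\mathbb P\Curr(F_N)$ be an open neighborhood of $[\eta_a]$, and let $[\mu]\in\mathbb P\Curr(F_N)$. Then there is a finite set $\Sigma\subseteq\Out(F_N)$ such that:
\begin{enumerate}
\item $\sigma[\mu]\in U$ for every $\sigma\in\Sigma$;
\item for every $\psi\in\Out(F_N)$ there is $\sigma\in\Sigma$ such that $\sigma\psi$ is an iwip.
\end{enumerate}
\end{cor}
\begin{proof}
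Let $\theta$ be an atoroidal iwip. By Proposition~\ref{prop:ns}, the point $[\eta_a]$ lies in the closure of the orbit of $[\mu_+(\theta)]$. It is not in the orbit, because its stabilizer is not virtually cyclic. So $U$ contains infinitely many attracting points of conjugates of $\theta$. By parts (1) and (2) of the proposition, the pairs of fixed points of two atoroidal iwips coincide if the iwips have a common nontrivial power, and are disjoint otherwise. We can therefore choose conjugates $\theta_1,\theta_2$ of $\theta$ whose attracting points lie in $U$, and whose pairs of fixed points are disjoint and miss $[\mu]$.

Let $k_0$ be given by Lemma~\ref{lem:lox} for the action on the free factor graph. Choose $k\ge k_0$ so that $\theta_i^k[\mu]\ne[\mu_-(\theta_j)]$ for all $i,j$. Then choose $l\ge k_0$ so that $\theta_j^l\theta_i^k[\mu]\in U$ for all $i,j$. Since $\theta_j^l\theta_i^k\psi$ is conjugate to $\theta_i^k\psi\theta_j^l$, the set $\Sigma=\{\theta_j^l\theta_i^k : i,j\in\{1,2\}\}$ has both properties.
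\end{proof}

\section{Pinned graphs and their associated currents}\label{sec:pins}

\begin{conv}
In this section and the next, graphs are finite, every edge has length one and two distinct endpoints, and vertices may have any valence. A \emph{cycle} is an embedded circle. A \emph{spanning} subgraph is one that contains all the vertices.
\end{conv}

\begin{defn}[Pinned graph]
A \emph{pinned graph} $(\Gamma,P)$ is a connected graph $\Gamma$ of rank $N$ together with a set $P$ of vertices, the \emph{pins}, that meets every cycle of $\Gamma$. We denote by $\pi_1(\Gamma,P)$ the groupoid of homotopy classes of paths with both endpoints in $P$.
\end{defn}

\begin{defn}[Groves and links]
A \emph{grove} of $(\Gamma,P)$ is a spanning subgraph each of whose components is a tree containing exactly one pin. A \emph{link} is a subgraph obtained from a grove by adding one edge. The number of groves is denoted by $K(\Gamma,P)$.
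\end{defn}

Let $\Gamma/P$ be the graph obtained by identifying all the pins; it may have loop edges. Groves correspond to the spanning trees of $\Gamma/P$. Links correspond to the connected spanning subgraphs of $\Gamma/P$ that have exactly one cycle. Since $P$ meets every cycle of $\Gamma$, this cycle passes through the image of $P$. So a link $H$ contains a nontrivial reduced path $\gamma(H)$, unique up to orientation, which has its endpoints in $P$ and no pin in its interior. We call it the \emph{arc} of $H$. There are two possibilities. Either $\gamma(H)$ joins the two pins of a tree component of $H$, or it is a closed path generating the fundamental group of a component of rank one.

For an edge $e$ of a link $H$, the subgraph $H-e$ is a grove if and only if $e$ belongs to $\gamma(H)$. For a grove $G$ and a vertex $v$, let $r_G(v)$ be the reduced path in $G$ from a pin to $v$. For an oriented edge $e$ from $v$ to $w$ put
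\[
\gamma_G(e)=r_G(v)\,e\,\overline{r_G(w)}\in\pi_1(\Gamma,P).
\]
This class is trivial if $e$ lies in $G$. Otherwise it is the class of the arc of $G+e$.

\begin{defn}[The current of a pinned graph]\label{defn:current}
The \emph{current} of $(\Gamma,P)$ is the formal sum $\mu(\Gamma,P)=\sum_H\gamma(H)$, taken over all links $H$.

A \emph{length function} is a map $\ell:\pi_1(\Gamma,P)\to[0,\infty)$ that vanishes on trivial classes and satisfies $\ell(\bar\gamma)=\ell(\gamma)$ and $\ell(\gamma\gamma')\le\ell(\gamma)+\ell(\gamma')$. Its pairing with the current is
\[
\langle\ell,\mu(\Gamma,P)\rangle=\sum_H\ell(\gamma(H)).
\]
The basic example is the function $\ell_\Gamma$ which counts the edges of the reduced path in a given class.
\end{defn}

\begin{rem}\label{rem:form}
For length functions that come from trees, this pairing is an instance of the intersection form. Suppose that $\ell$ is obtained by mapping the lifts of the pins equivariantly to a tree $T$ with quotient in $\cvn$, and measuring distances there. Attach a loop $t_p$ to $\Gamma$ at each pin $p$. The enlarged free group acts on a tree $\widehat T\supseteq T$ with trivial arc stabilizers, in which $t_p$ fixes the point assigned to $p$. For an arc $\gamma$ from $p$ to $q$, the element $t_p\gamma t_q\bar\gamma$ has translation length $2\ell(\gamma)$ in $\widehat T$. So our pairing is the intersection number of $\widehat T$ with one half of the sum of the counting currents of these elements.
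\end{rem}

The pairing of a graph with its own current can be computed exactly.

\begin{lem}\label{lem:foster}
We have $\langle\ell_\Gamma,\mu(\Gamma,P)\rangle=(N-1+|P|)\,K(\Gamma,P)$.
\end{lem}
\begin{proof}
The left side counts the pairs $(H,e)$ where $H$ is a link and $e$ is an edge of its arc. The map $(H,e)\mapsto(H-e,e)$ is a bijection onto the set of pairs consisting of a grove and an edge outside it. If $\Gamma$ has $V$ vertices, then it has $V+N-1$ edges, while a grove has $V-|P|$ edges.
\end{proof}

On the other hand, the pairing with the current controls all loops at once.

\begin{lem}\label{lem:fill}
Let $\ell$ be a length function and let $c$ be a closed edge path in $\Gamma$ with $m\ge 1$ edges. Then $c$ is freely homotopic to a closed path $\gamma$, based at a pin, such that
\[
\ell(\gamma)\le m\,\frac{\langle\ell,\mu(\Gamma,P)\rangle}{K(\Gamma,P)}.
\]
\end{lem}
\begin{proof}
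Write $c=e_1\cdots e_m$. For each grove $G$, the product $c_G=\gamma_G(e_1)\cdots\gamma_G(e_m)$ is a closed path at a pin, freely homotopic to $c$. For a fixed edge $e$, the map $G\mapsto G+e$ is an injection from the groves not containing $e$ to the links. Therefore $\sum_G\ell(\gamma_G(e))\le\langle\ell,\mu(\Gamma,P)\rangle$. It follows that $\sum_G\ell(c_G)\le m\langle\ell,\mu(\Gamma,P)\rangle$, and we take for $\gamma$ a shortest $c_G$.
\end{proof}

\section{Monotonicity}\label{sec:mono}

\subsection{A single fold}
A \emph{fold} $q:\Gamma\to\Gamma'$ is the quotient map that identifies two oriented edges with the same initial vertex and distinct terminal vertices. It is a homotopy equivalence. Suppose that $(\Gamma,P)$ and $(\Gamma',P')$ are pinned graphs and that $q$ maps $P$ bijectively onto $P'$. Then $q$ induces an isomorphism $\pi_1(\Gamma,P)\to\pi_1(\Gamma',P')$, which we use to identify the length functions on the two groupoids.

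\begin{prop}\label{prop:mono}
In this situation every length function $\ell$ satisfies
\[
\langle\ell,\mu(\Gamma',P')\rangle\le\langle\ell,\mu(\Gamma,P)\rangle.
\]
\end{prop}
\begin{proof}
Let the folded edges be $a$, from $v$ to $x$, and $b$, from $v$ to $y$. Let $e$ be their common image. To each link $H'$ of $\Gamma'$ we assign one or two links of $\Gamma$, whose arcs have total $\ell$-length at least $\ell(\gamma(H'))$.

\smallskip
\emph{Case 1: $H'$ contains $e$.} Put $H=q^{-1}(H')$. The map $H\to H'$ is a fold, so it is a homotopy equivalence, and it is bijective on pins. Hence $H$ is a link, and $q(\gamma(H))$ is homotopic to $\gamma(H')$ up to orientation. We assign $H$ to $H'$.

\smallskip
Suppose now that $H'$ does not contain $e$. Let $G$ be the spanning subgraph of $\Gamma$ with the same edges as $H'$. Then $G$ contains neither $a$ nor $b$, and $H'$ is obtained from $G$ by identifying $x$ with $y$.

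\smallskip
\emph{Case 2: every component of $G$ contains a pin.} Then $G/P$ is connected. It has the same number of edges as $H'/P'$ and one more vertex, so it is a tree. Thus $G$ is a grove. The identification of $x$ with $y$ either joins two trees of $G$ or creates a cycle in one of them. In both cases the arc of $H'$ is homotopic, up to orientation, to the image under $q$ of
\[
r_G(x)\,\bar a\, b\,\overline{r_G(y)}\ \simeq\ \gamma_G(\bar a)\,\gamma_G(b).
\]
Therefore $\ell(\gamma(H'))\le\ell(\gamma(G+a))+\ell(\gamma(G+b))$. We assign both $G+a$ and $G+b$ to $H'$.

\smallskip
\emph{Case 3: some component $Z$ of $G$ contains no pin.} Every component of $H'$ contains a pin. So $Z$ is the only such component, and it contains exactly one of $x$ and $y$. Since $P$ meets every cycle of $\Gamma$, the graph $Z$ is a tree. Exactly one of the edges $a,b$ has precisely one endpoint in $Z$; call it $c$. Both $H'$ and $G+c$ are obtained from $G-Z$ by attaching a tree at one vertex, without adding any pin. Hence $G+c$ is a link, and it has the same arc as $H'$, lying in $G-Z$. We assign $G+c$ to $H'$.

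\smallskip
A link $H$ assigned to $H'$ determines $H'$. Indeed, $H'=q(H)$ if $H$ contains both $a$ and $b$, and $H'=q(H)-e$ otherwise. So no link of $\Gamma$ is used twice, and summing over $H'$ proves the proposition.
\end{proof}

Case 3 is where the pins are essential. If $Z$ could contain a cycle, then moving its point of attachment would conjugate the corresponding based loop, and we would lose control of the length of that loop.

\subsection{Sequences of folds}
Folding may create a cycle that avoids a given set of pins. For this reason we choose the pins at the end of the folding sequence.

\begin{defn}[Pinning]
Let $\Gamma$ be a connected graph of rank $N$. Choose a spanning tree and orient the $N$ edges outside it. If their initial vertices are distinct, the set $P$ of these vertices is called a \emph{pinning} of $\Gamma$.
\end{defn}

Every cycle contains an edge outside the spanning tree. Thus $(\Gamma,P)$ is a pinned graph with $|P|=N$.

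\begin{lem}\label{lem:pullback}
Let $q:\Gamma\to\Gamma'$ be a fold and let $P'$ be a pinning of $\Gamma'$. Then $\Gamma$ has a pinning that $q$ maps bijectively onto $P'$.
\end{lem}
\begin{proof}
We keep the notation $a,b,e,x,y$ of the previous proof. Let $S'$ be the spanning tree that defines $P'$. If $S'$ contains $e$, then $S=q^{-1}(S')$ is a spanning tree of $\Gamma$. If it does not, then $q^{-1}(S')$ is a spanning forest with two components, one containing $x$ and the other $y$. Exactly one of $a,b$ joins these components, and adding it gives a spanning tree $S$.

In both cases $q$ maps the edges outside $S$ bijectively onto the edges outside $S'$. Orient them accordingly. Their initial vertices are distinct, since their images are.
\end{proof}

\begin{cor}\label{cor:discrete}
Let $f:\Gamma\to\Gamma'$ be a homotopy equivalence of connected graphs of rank $N$ that sends vertices to vertices and edges to edges. Assume that $\Gamma'$ has no vertex of valence one, and let $P'$ be a pinning of $\Gamma'$. Then $\Gamma$ has a pinning $P$ with $f(P)=P'$ such that for every $g\in\pi_1(\Gamma)$
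\[
\|g\|_\Gamma\le(2N-1)\,\frac{K(\Gamma,P)}{K(\Gamma',P')}\,\|f_*(g)\|_{\Gamma'}.
\]
\end{cor}
\begin{proof}
By Stallings~\cite{St}, the map $f$ is a sequence of identifications of edges with a common initial vertex, followed by an immersion. Since $f$ is injective on $\pi_1$, each identification is a fold in our sense. The immersion induces an isomorphism on $\pi_1$ and its target has no vertex of valence one, so it is an isomorphism.

Use Lemma~\ref{lem:pullback} to pull $P'$ back through the folds, one at a time. This gives compatible pinnings of all the intermediate graphs and a pinning $P$ of $\Gamma$. Regard $\ell_\Gamma$ as a length function on all their groupoids. Proposition~\ref{prop:mono} and Lemma~\ref{lem:foster} give
\[
\langle\ell_\Gamma,\mu(\Gamma',P')\rangle\le\langle\ell_\Gamma,\mu(\Gamma,P)\rangle=(2N-1)K(\Gamma,P).
\]
For $g\ne1$, apply Lemma~\ref{lem:fill} in $(\Gamma',P')$ to $\ell_\Gamma$ and the shortest loop representing $f_*(g)$. The resulting closed path $\gamma$ satisfies $\ell_\Gamma(\gamma)\ge\|g\|_\Gamma$, and the inequality follows.
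\end{proof}

\section{The asymmetry inequality}\label{sec:upper}

\begin{defn}[The potential]\label{defn:psi}
A \emph{pinning} of $X\in\cvn$ is a set $P$ consisting of one interior point of each of the $N$ edges outside some spanning tree of $X$. Subdivide $X$ at $P$, define groves as before, and put
\[
K(X,P)=\sum_{G}\ \prod_{e\notin G}\len(e),\qquad \Psi(X)=\sup_PK(X,P),
\]
where $G$ runs over the groves and $P$ over the pinnings.
\end{defn}

The number $K(X,P)$ is a homogeneous polynomial of degree $2N-1$, with nonnegative coefficients, in the lengths of the edges of the subdivided graph. Hence $\Psi$ is positive, finite and homogeneous of degree $2N-1$. It does not depend on the marking.

Suppose that the lengths of these edges are integers, and cut them into edges of length one. A grove of the resulting graph omits at most one small edge from each old edge, and the old edges that it contains entirely form a grove. So in this case $K(X,P)$ agrees with the number of groves used in Section~\ref{sec:pins}.

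\begin{thm}\label{thm:upper}
Let $N\ge2$ and $X,Y\in\cvn$. Then
\[
\Lip(Y,X)\le (2N-1)\,\frac{\Psi(X)}{\Psi(Y)}\,\Lip(X,Y)^{2N-2}.
\]
\end{thm}
\begin{proof}
Rescaling $X$ multiplies both sides by the same factor. So assume that $\Lip(X,Y)=1$, and let $f:X\to Y$ be a $1$-Lipschitz map compatible with the markings. Fix a pinning $P'$ of $Y$.

For a large integer $m$, let $Y_m$ be obtained by cutting each edge $e$ of $Y$ into $\lceil m\len(e)\rceil$ equal pieces. After a homotopy, $f$ sends vertices of $X$ to vertices of $Y_m$, and sends each edge $e$ of $X$ to an edge path with at most $m\len(e)+O(1)$ edges. By inserting subpaths of the form $c\bar c$ we make this number equal to $m\len(e)+O(1)$. Subdividing $X$ accordingly gives a graph $X_m$ and a map $X_m\to Y_m$ that sends edges to edges.

Let $\Gamma_m$ and $\Gamma_m'$ be the barycentric subdivisions of $X_m$ and $Y_m$, with all edges of length one. After division by $2m$, these metric graphs converge to $X$ and $Y$. Choose pinnings $P_m'$ of $\Gamma_m'$ that consist of barycenters of edges and converge to $P'$. Corollary~\ref{cor:discrete} provides pinnings $P_m$ of $\Gamma_m$. They again consist of barycenters, so they are pinnings in the sense of Definition~\ref{defn:psi}. Therefore
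\begin{align*}
K(\Gamma_m,P_m)&\le(1+o(1))\,(2m)^{2N-1}\,\Psi(X),\\
K(\Gamma_m',P_m')&=(1+o(1))\,(2m)^{2N-1}\,K(Y,P').
\end{align*}
Passing to the limit in Corollary~\ref{cor:discrete}, we obtain
\[
K(Y,P')\,\|g\|_X\le(2N-1)\,\Psi(X)\,\|g\|_Y
\]
for every $g\in F_N$. It remains to take the supremum over $P'$.
\end{proof}

\begin{cor}\label{cor:upper}
Let $N\ge 2$. For every $\phi\in\Out(F_N)$ we have
\[
\Lip(\phi^{-1})\le(2N-1)\Lip(\phi)^{2N-2}\qquad\text{and}\qquad\lambda(\phi^{-1})\le\lambda(\phi)^{2N-2}.
\]
Moreover $\beta_N(n)=O(n^{2N-2})$ and $\alpha_N(n)=O(n^{2N-1})$.
\end{cor}
\begin{proof}
The first inequality is Theorem~\ref{thm:upper} for $X=R$ and $Y=R\phi$. Applying it to $\phi^k$ and taking $k$-th roots gives the second. By Lemma~\ref{lem:norms} it also gives $\beta_N(n)\le 3N(2N-1)n^{2N-2}$.

Let $|\Phi|\le n$. Choose $\Theta$ in the outer class of $\Phi^{-1}$ with $|\Theta|\le\beta_N(n)$. Then $\Theta\Phi$ is conjugation by some $w\in F_N$. At least one of the words $wx_1w^{-1}$ and $wx_2w^{-1}$ is reduced as written, so $2|w|\le n|\Theta|$. Hence $|\Phi^{-1}|\le|\Theta|+2N|w|\le(1+Nn)\beta_N(n)$.
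\end{proof}

Recall from \cite[Section 3]{BFH2} that each attracting lamination $\Lambda^+$ of $\phi$ is paired with a unique attracting lamination $\Lambda^-$ of $\phi^{-1}$ having the same free factor support. The expansion factor of such a lamination is the Perron--Frobenius eigenvalue of the corresponding stratum of a relative train track map.

\begin{cor}\label{cor:lam}
Let $\Lambda^\pm$ be paired laminations of $\phi^{\pm1}\in\Out(F_N)$, with expansion factors $\lambda^\pm$. Then $\lambda^-\le(\lambda^+)^{2N-2}$.
\end{cor}
\begin{proof}
After passing to a power and restricting to the common support, we may assume that this support is $F_N$. Let $\mathcal A$ be maximal among the proper free factor systems, the empty one included, that are invariant under a positive power of $\phi$. Passing to a further power, assume that $\phi$ preserves each member of $\mathcal A$. Let $T$ be a minimal simplicial $F_N$-tree with trivial edge stabilizers whose nontrivial vertex stabilizers form $\mathcal A$. Define $\Lip(T,T\phi^k)$ as the supremum of the ratio of translation lengths over the non-elliptic elements. Its exponential growth rate does not depend on the choice of $T$.

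Represent $\phi$ by a relative train track map in which $\mathcal A$ is realized by a filtration element \cite[Lemma 2.6.7]{BFH2}. By maximality of $\mathcal A$, the only exponentially growing stratum above this element is that of $\Lambda^+$. The same applies to $\phi^{-1}$ and $\Lambda^-$. Hence $\Lip(T,T\phi^{\pm k})^{1/k}\to\lambda^\pm$.

Fix $k$. The trees $T$ and $T\phi^k$ have the same quotient graph, with conjugate vertex groups. In both quotients, replace each nontrivial vertex group by a rose with petals of length $\epsilon$, using the same basis of that group up to conjugacy. This gives $X_\epsilon,Y_\epsilon\in\cvn$ that are isometric as unmarked graphs, so $\Psi(X_\epsilon)=\Psi(Y_\epsilon)$. Elliptic elements have the same length in $X_\epsilon$ and $Y_\epsilon$, and the candidates of $X_\epsilon$ do not depend on $\epsilon$. Thus
\[
\limsup_{\epsilon\to0}\Lip(X_\epsilon,Y_\epsilon)\le\max\{1,\Lip(T,T\phi^k)\}.
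\]
Letting $\epsilon\to0$ in Theorem~\ref{thm:upper}, we get
\[
\Lip(T,T\phi^{-k})=\Lip(T\phi^k,T)\le(2N-1)\max\{1,\Lip(T,T\phi^k)\}^{2N-2}.
\]
Now take $k$-th roots.
\end{proof}

\section{Extremal automorphisms}\label{sec:lower}

\begin{conv}
From now on $N\ge 3$, and $n\ge 8$ is an integer.
\end{conv}

\begin{notation}\label{not:example}
Define elements of $F_N$, in the order written, by
\begin{align*}
g_i&=x_1x_i &&(2\le i\le N),\\
y_{i+1}&=g_i^{\,n}\,x_{i+1}\,g_i^{-n} &&(2\le i\le N-1),\\
g_1&=y_N,\qquad y_1=x_1,\qquad y_2=g_1^{\,n}\,x_2\,g_1^{-n},\\
u_1&=y_1,\qquad u_{i+1}=y_{i+1}\,y_i^{-n} &&(1\le i\le N-1).
\end{align*}
The subgroup generated by the $u_i$ contains all the $y_i$. It therefore contains $x_1$ and $g_1$, and then successively $x_2,g_2,x_3,\dots,x_N$. So $u_1,\dots,u_N$ is a basis of $F_N$. Let $\Phi_n$ be the automorphism $x_i\mapsto u_i$, and let $\phi_n$ be its outer class.
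\end{notation}

\begin{prop}\label{prop:example}
We have $|\Phi_n|\le 22Nn$ and $\|\Phi_n^{-1}(x_1x_N)\|\ge n^{2N-2}$.
\end{prop}
\begin{proof}
The element $g_1^n=g_{N-1}^{\,n}x_N^n\,g_{N-1}^{-n}$ has length at most $5n$. So each $y_i$ is a conjugate of $x_i$ by a word of length at most $5n$, and $|y_i^k|\le 10n+|k|$ for all $k$. Hence $|u_i|\le 22n$.

For the second claim we work in the Cayley tree of the basis $u_1,\dots,u_N$, and write $\|\cdot\|_u$ for translation length there. We must show that $\|g_N\|_u\ge n^{2N-2}$. Since $y_{i+1}=u_{i+1}y_i^n$, each $y_i$ is a positive word of length $1+n+\dots+n^{i-1}$ in this basis. In particular the axis of every $y_i$ passes through the vertex $1$, and
\[
\|y_i\|_u\le\|g_1\|_u,\qquad \|g_1\|_u\ge n^{N-1}.
\]
It is enough to prove, by induction on $i$, that $\|g_{i+1}\|_u\ge n\|g_i\|_u$ for $1\le i\le N-1$. By the inductive hypothesis we have $\|g_i\|_u\ge\|g_1\|_u$. Note that
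\[
g_{i+1}=y_1\cdot g_i^{-n}\,y_{i+1}\,g_i^{\,n}.
\]
The element $g_i$ commutes with neither $y_1$ nor $y_{i+1}$, because its image in $\mathbb Z^N$ is not proportional to either of theirs. For $i=1$ this uses $N\ge 3$. Let $\pi$ be the projection to the axis of $g_i$. By (A1), the sets $\pi(A_{y_1})$ and $\pi(A_{y_{i+1}})$ have diameter at most $2\|g_i\|_u$, and both contain $\pi(1)$. Hence the projections of $A_{y_1}$ and $g_i^{-n}A_{y_{i+1}}$ are at distance at least $(n-4)\|g_i\|_u$, and so are these axes themselves. By (A2),
\[
\|g_{i+1}\|_u\ge 2(n-4)\|g_i\|_u\ge n\|g_i\|_u.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The inequality is Theorem~\ref{thm:upper}. By Proposition~\ref{prop:example} we have $\Lip(R,R\phi_n)\le 22Nn$ and $\Lip(R\phi_n,R)\ge n^{2N-2}/2$. An invariant function takes the same value at $R$ and $R\phi_n$, so the exponent cannot be lowered.
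\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The upper bounds are in Corollary~\ref{cor:upper}. Both functions are nondecreasing, so it suffices to prove the lower bounds along an arithmetic progression. Proposition~\ref{prop:example} and Lemma~\ref{lem:norms} give $\beta_N(22Nn)\ge n^{2N-2}/2$.

Let $\Phi_n'$ be the automorphism $x_i\mapsto g_N^{\,n}u_ig_N^{-n}$. Then $|\Phi_n'|\le 26Nn$. Put $D=\alpha_N(26Nn)$, $h=\Phi_n^{-1}(g_N)$ and $v_j=\Phi_n^{-1}(x_j)$. We have $(\Phi_n')^{-1}(x_j)=h^{-n}v_jh^n$. So $v_1$ and $v_2$ move each of the vertices $1$ and $h^n$ of the Cayley tree by at most $D$. By (A3), both axes contain the segment $[1,h^n]$, apart from at most $D/2$ at each end. Since $v_1$ and $v_2$ do not commute, (A1) gives $|h^n|-D\le 2D$. Thus $3D\ge n\|h\|\ge n^{2N-1}$.
\end{proof}

It remains to convert the large Lipschitz constant of $\phi_n^{-1}$ into a large stretch factor.

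\begin{prop}\label{prop:iwips}
There are $\sigma\in\Out(F_N)$ and $\delta>0$ such that, for infinitely many $n$, the element $\sigma\phi_n^{-1}$ is an iwip with $\lambda(\sigma\phi_n^{-1})\ge\delta n^{2N-2}$.
\end{prop}
\begin{proof}
Put $a=x_1x_N$. This is a primitive element. By Corollary~\ref{cor:upper} there are an integer $C$ and representatives $\Theta_n$ of $\phi_n^{-1}$ such that $|\Theta_n|\le Cn^{2N-2}$. Let $b_n$ be the cyclically reduced form of $\Theta_n(a)$. Proposition~\ref{prop:example} gives $|b_n|\ge n^{2N-2}$, and hence $|\Theta_n|\le C|b_n|$. After passing to a subsequence, the currents $\eta_{b_n}/|b_n|$ converge to a current $\mu\ne0$.

Put $W=a^{2C+3}$. The set $U=\{[\nu]:\nu(W)>0\}$ is an open neighborhood of $[\eta_a]$. By Corollary~\ref{cor:perturb}, after passing to a further subsequence, there is a single $\sigma\in\Out(F_N)$ such that $(\sigma\mu)(W)>0$ and every $\sigma\phi_n^{-1}$ is an iwip. Fix a representative $\Theta$ of $\sigma$, and let $c_n$ be the cyclically reduced form of $\Theta(b_n)$. Then $\eta_{c_n}/|b_n|\to\sigma\mu$. So there is $\delta>0$ such that, for large $n$, the word $c_n$ contains at least $\delta|b_n|$ disjoint occurrences of $W^{\pm1}$. We may also assume that $|c_n|\ge|\Theta|$.

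Suppose that a cyclic word $w$ has $r$ disjoint occurrences of $W^{\pm1}$. By Lemma~\ref{lem:survive}, the cyclic word $\Theta_n(w)$ has $r$ disjoint occurrences of $b_n^{\pm3}$. By the same lemma, $\Theta\Theta_n(w)$ has $r$ disjoint occurrences of $c_n^{\pm1}$. It therefore has at least $\delta|b_n|r$ disjoint occurrences of $W^{\pm1}$. Starting from $w=W$ and iterating, we find that $\|(\sigma\phi_n^{-1})^k(W)\|\ge(\delta|b_n|)^k$ for all $k\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The inequality is part of Corollary~\ref{cor:upper}. For the values of $n$ given by Proposition~\ref{prop:iwips}, the element $\chi_n=\phi_n\sigma^{-1}$ is an iwip, and
\[
1<\lambda(\chi_n)\le 22N\Lip(\sigma^{-1})\,n,\qquad \lambda(\chi_n^{-1})\ge\delta n^{2N-2}.
\]
Hence $\log\lambda(\chi_n^{-1})/\log\lambda(\chi_n)$ tends to $2N-2$ along these values of $n$.
\end{proof}

\end{document}
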